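\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
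\newcommand{\coker}{\operatorname{coker}}

\title{Parity of self-dual Artin representations\\ in Mordell--Weil groups of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the multiplicity of any self-dual Artin representation in the
Mordell--Weil group of an elliptic curve over a number field has the parity
predicted by the twisted root number, provided that the Tate--Shafarevich group is
finite. Serre's induction theorem for real characters reduces the problem to
dihedral representations. We treat these at all primes, including $2$,
and for all reduction types.
\end{abstract}

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, and $F/K$ a finite Galois
extension with group $G$. A theorem of T.~and V.~Dokchitser \cite{DD11} says that
$(-1)^{\rk E(K)}$ equals the root number of $E/K$ when the relevant
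Tate--Shafarevich group is finite. The Birch--Swinnerton-Dyer conjecture for Artin
twists predicts more. For a complex representation $\tau$ of $G$, put
$r(E,\tau):=\langle\tau,E(F)\otimes\C\rangle$, and let
$w(E,\tau)=\prod_v w(E/K_v,\tau)$ be the root number of the twist of $E$ by $\tau$.
The \emph{parity conjecture for twists}, see \cite[Sect.~2.4]{CKD}, asserts that
\begin{equation}\label{parity}
(-1)^{r(E,\tau)}=w(E,\tau)\qquad\text{for all self-dual $\tau$.}
\end{equation}
Our main result proves it under a finiteness hypothesis of the same kind.

\begin{theorem}\label{mainthm}
Suppose that the $p$-primary part of $\Sha(E/F(E[2]))$ is finite for each prime $p$
dividing $6|G|$. Then \eqref{parity} holds for every self-dual complex
representation $\tau$ of $G$.
\end{theorem}

No condition is imposed on $K$, on $G$, on the ramification of $F/K$, or on the
reduction of $E$. The plan is the one by which Pasechnik \cite{Pa} realises real
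representations over real cyclotomic fields. An obstruction of order two which
behaves well under induction need only be tested on the characters in Serre's
induction theorem \cite{Se71}, and among these the dihedral ones are the real issue.

\paragraph{Remark.} Galois conjugate representations have the same multiplicity in
$E(F)\otimes\C$. If an irreducible $\tau$ has an even number of conjugates, its orbit
therefore contributes an even number to the rank of $E$ over every subfield of $F$,
and to the rank of every abelian variety obtained by twisting $E$ by a
$\Z G$-lattice. So \eqref{parity} carries information which the parities of these
ranks do not. An example is a faithful irreducible representation of the dihedral
group of order $30$.

Recall that there is a Selmer version of $r(E,\tau)$. Fix a prime $p$ and embeddings
of $\overline\Q$ in $\C$ and $\overline\Q_p$, and put
\[
r_p(E,\tau):=\bigl\langle\tau,\ \Hom(\Sel_{p^\infty}(E/F),\Q_p/\Z_p)
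\otimes\overline\Q_p\bigr\rangle .
\]
This does not depend on $F$, and equals $r(E,\tau)$ if $\Sha(E/F)[p^\infty]$ is finite.

Let $M/K$ be a quadratic extension of local or global fields. A character $\chi$ of
finite order of the absolute Galois group $G_M$ is \emph{anticyclotomic} if
$\chi(g^2)=1$ for all $g\in G_K\setminus G_M$. In terms of class field theory, $\chi$ is
trivial on $K^\times$ in the local case, and on the id\`eles of $K$ in the global
case. We write $\phi_\chi:=\Ind_{G_M}^{G_K}\chi$; this is an orthogonal representation.

Our second result supplies the dihedral case. It is unconditional.

\begin{theorem}\label{dihthm}
Let $M/K$ be a quadratic extension of number fields, $E/K$ an elliptic curve, and
$p$ any prime. Let $\chi,\chi'$ be anticyclotomic characters of $G_M$ such that
$\chi/\chi'$ has $p$-power order. Then
\[
(-1)^{r_p(E,\phi_\chi)}\,w(E,\phi_\chi)=(-1)^{r_p(E,\phi_{\chi'})}\,w(E,\phi_{\chi'}).
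\]
\end{theorem}

The proof writes the quotient of the two sides as a product of local signs, following
Mazur and Rubin \cite{MR}. Each sign is then determined by placing it in a global
situation where Heegner points give both Selmer ranks. The only local sign we have to
compute by hand is that of a Tate curve (Lemma~\ref{tate}).

\section{Proof of Theorem~\ref{mainthm}}

We assume Theorem~\ref{dihthm} in this section, and use two known results.

\begin{theorem}[Serre \cite{Se71}, {\cite[(73.18)]{CR}}]\label{serre}
Every character of $G$ afforded by a real representation is an integral combination
of characters $\Ind_H^G\phi$, where $H\le G$ and $\phi$ is one of the following:
\begin{enumerate}
\item[(a)] a homomorphism $H\to\{\pm1\}$;
\item[(b)] $\lambda+\overline\lambda$, with $\lambda$ a linear character of $H$;
\item[(c)] an irreducible character of degree $2$ of a dihedral quotient of $H$.
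\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.2]{DD11}}]\label{dd}
Let $E$ be an elliptic curve over a number field $L$. If $\Sha(E/L(E[2]))$ has finite
$2$- and $3$-primary parts, then $(-1)^{\rk E(L)}=w(E/L)$.
\end{theorem}

For $K\subseteq L\subseteq F$ and a self-dual virtual character $\sigma$ of
$\Gal(F/L)$, put
\[
\Delta_L(\sigma):=(-1)^{r(E/L,\sigma)}\,w(E/L,\sigma).
\]
This sign is multiplicative in $\sigma$ and invariant under induction, and
$w(E/L,\sigma+\overline\sigma)=1$ for every $\sigma$; see \cite[Thm.~2.16]{CKD}.
In a finite Galois extension the restriction map on Tate--Shafarevich groups has
finite kernel. Hence our hypothesis passes to all subfields of $F(E[2])$ containing
$K$, and Theorem~\ref{dd} gives
\begin{equation}\label{base}
\Delta_L(1)=1\qquad\text{for all $K\subseteq L\subseteq F$.}
\end{equation}

A self-dual $\tau$ is the sum of a representation realisable over $\R$ and of
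irreducible symplectic representations. An irreducible symplectic representation has
even multiplicity in $E(F)\otimes\C$, as the latter is defined over $\R$, and its root
number is $1$ by \cite[Prop.~8]{Ro}. So we may take $\tau$ realisable over $\R$.
By Theorem~\ref{serre} it is enough to show that $\Delta_L(\phi)=1$, where $L=F^H$ and
$\phi$ is as in (a), (b) or (c).

In case (a), either $\phi=1$, or $1+\phi$ is induced from the trivial character of a
quadratic extension of $L$ in $F$. Both possibilities are covered by \eqref{base}.

In case (b), $\lambda$ and $\overline\lambda$ have equal multiplicities in
$E(F)\otimes\C$, and the root number is $1$.

In case (c), $\phi=\phi_\chi$ for a quadratic extension $M/L$ in $F$ and an
anticyclotomic character $\chi$ of $\Gal(F/M)$. Removing the primary components of
$\chi$ one at a time gives anticyclotomic characters
$\chi=\chi_0,\chi_1,\dots,\chi_s=1$ of $\Gal(F/M)$, where $\chi_{i-1}/\chi_i$ has order a
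power of a prime $p_i$ dividing $|G|$. Since $\Sha(E/F)[p_i^\infty]$ is finite, we have
$r_{p_i}=r$. Thus Theorem~\ref{dihthm} gives
$\Delta_L(\phi_{\chi_{i-1}})=\Delta_L(\phi_{\chi_i})$ for each $i$, and
\[
\Delta_L(\phi)=\Delta_L(\phi_1)=\Delta_M(1)=1 .
\]
Theorem~\ref{mainthm} follows.

\section{Proof of Theorem~\ref{dihthm}}

Let $\cL\subset\overline\Q$ be a number field containing the values of the characters
under discussion. Denote by $\cO$ its ring of integers, by $\fd$ its different, and by
$\fp$ the prime given by $\overline\Q\to\overline\Q_p$. Let $R$ be the completion of $\cO$ at
$\fp$, and $k:=\cO/\fp$. Choose $\pi\in\fp\setminus\fp^2$ and
$a\in\fp^{-1}\fd^{-1}\setminus\fd^{-1}$.

For a finite $\cO$-module $Y$, let $\ell(Y)$ be the length of $Y\otimes_\cO R$. For an
$\cO$-linear map $h$ with finite kernel and cokernel, put
$z(h):=\ell(\coker h)-\ell(\ker h)$. This is additive in compositions and in short
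exact sequences. If $h$ is an isogeny, $z(h\,|\,L)$ refers to the induced map on
$L$-points. An $\cO$-linear isogeny whose kernel has no $\fp$-primary part is invertible
up to an element of $\cO\setminus\fp$, so for our purposes it is an isomorphism.

For an $\cO$-lattice $N$ with a Galois action of finite image, let $E_N$ be the
abelian variety with $E_N(\overline K)=E(\overline K)\otimes_\Z N$, see \cite{MRS}. Its dual is
$E_{N^*}$, where $N^*=\Hom(N,\Z)$, and induction of lattices corresponds to Weil
restriction.

We recall the local constants of \cite{MR}. Let $E$ be defined over a local field
$\cM$ of characteristic $0$, and let $\xi,\xi'$ be characters of $G_\cM$ of finite order with
$\xi/\xi'$ of $p$-power order. They have the same reduction $\overline\xi$ modulo $\fp$. The
isogeny $E_{\fp(\xi)}\to E_{\cO(\xi)}$ has kernel
$\overline W:=E[p]\otimes k(\overline\xi)$. Let $\cF_\xi\subseteq H^1(\cM,\overline W)$ be the
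Kummer image of $E_{\cO(\xi)}(\cM)$, define $\cF_{\xi'}$ likewise, and put
\[
\delta(E/\cM,\xi,\xi'):=\dim_k\cF_\xi/(\cF_\xi\cap\cF_{\xi'}).
\]
The Lie algebra of $E_{\cO(\xi)}$ is free of rank one over $\cM\otimes_\Q\cL$. Computing
$z(\pi)$ on an open subgroup of finite index of $E_{\cO(\xi)}(\cM)$, we get
\begin{equation}\label{dimF}
\dim\cF_\xi-\dim H^0(\cM,\overline W)=d(\cM).
\end{equation}
Here $d(\cM)$ is $[\cM:\Q_p]$ for $p$-adic $\cM$, is $-[\cM:\R]$ for archimedean $\cM$, and
is $0$ otherwise. In particular $\delta$ is symmetric in $\xi$ and $\xi'$.

Now let
\[
N(\xi,\xi'):=\{(x,y)\in\cO(\xi)\oplus\cO(\xi'):\ x\equiv y \bmod\fp\}.
\]
The isogeny $f_{\xi,\xi'}:E_{N(\xi,\xi')}\to E_{\cO(\xi)}\times E_{\cO(\xi')}$ has kernel
$\overline W$, and its Kummer image is $\cF_\xi+\cF_{\xi'}$. By \eqref{dimF},
\begin{equation}\label{zdelta}
z(f_{\xi,\xi'}\,|\,\cM)=d(\cM)+\delta(E/\cM,\xi,\xi').
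\end{equation}

Below, \emph{nonsplit} always refers to a finite place $v$ of $K$ with a single place of
$M$ above it. For such $v$ the local component $\chi_v$ is anticyclotomic for
$M_v/K_v$. It is trivial when both $M_v/K_v$ and $\chi_v$ are unramified.

\begin{lemma}\label{global}
In the setting of Theorem~\ref{dihthm},
\[
r_p(E,\phi_\chi)+r_p(E,\phi_{\chi'})\equiv
\sum_{v\ \mathrm{nonsplit}}\delta(E/M_v,\chi_v,\chi'_v)\pmod 2 .
\]
\end{lemma}
\begin{proof}
Let $N_1$ and $N_2$ be the lattices induced from $\cO(\chi)\oplus\cO(\chi')$ and
$N(\chi,\chi')$, and put $A_i:=E_{N_i}$. Let $f:A_2\to A_1$ be the Weil restriction of
$f_{\chi,\chi'}$. Multiplication by $\pi$ gives $g:A_1\to A_2$, with $fg=\pi$ and $gf=\pi$.

Fix $c\in G_K\setminus G_M$. Then $N_1$ has coordinates $x_1,x_2,y_1,y_2$ on which $G_M$ acts
by $\chi,\chi^{-1},\chi',\chi'^{-1}$, while $c$ exchanges the indices $1$ and $2$. The sublattice
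$N_2$ is given by $x_j\equiv y_j\bmod\fp$. The quadratic form
\[
Q:=x_1x_2-y_1y_2
\]
is $G_K$-invariant, and its polar form $b$ is perfect on $N_1$. Moreover
$Q(N_2)\subseteq\fp$, and $\pi^{-1}b$ is perfect on $N_2\otimes R$, since $N_1/N_2\cong k^2$.
Put $Q_1:=\pi aQ$ on $N_1$ and $Q_2:=aQ$ on $N_2$. The forms $\Tr_{\cL/\Q}Q_i$ are
$\Z$-valued. Their polar forms define $\cO$-linear isogenies
$\lambda_i:A_i\to A_i^\vee$ whose kernels have no $\fp$-primary part, and
\begin{equation}\label{dual}
f^\vee\lambda_1=\lambda_2\,g .
\end{equation}

Let $S_i$ be the $\fp$-primary part of $\Sha(A_i/K)$, let $D_i$ be its maximal divisible
subgroup, and let $C_i:=S_i/D_i$. The Cassels--Tate pairing $\langle x,\lambda_iy\rangle$ is
perfect on the finite module $C_i$, and $\cO$ is self-adjoint for it. We claim that
$\ell(C_i)$ is even.

An element $u\in N_i^*$ defines a map $A_i\to E$ over $\overline K$. Let $\mathcal P$ be the
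Poincar\'e bundle on $E\times E$. The rule $(u,u')\mapsto(u,u')^*\mathcal P$ is
bi-additive, symmetric and Galois equivariant. It therefore defines an equivariant map
from $\operatorname{Sym}^2N_i^*$, the group of integral quadratic forms on $N_i$, to
$\operatorname{Pic}(A_{i,\overline K})$. For $t\in\cO$, the image of $\Tr(tQ_i)$ is a Galois
invariant line bundle class, and the associated homomorphism $A_i\to A_i^\vee$ is
$\pm t\lambda_i$. By Tate's theorem the pairing attached to such a homomorphism is
alternating, see \cite[Thm.~5]{PS}. So $\langle tx,\lambda_ix\rangle=0$ for all $t$ and $x$.
Consequently $(x,y)\mapsto(t\mapsto\langle tx,\lambda_iy\rangle)$ is a perfect alternating
$R$-bilinear pairing on $C_i$ with values in
$\Hom(\cO,\Q/\Z)[\fp^\infty]\cong\operatorname{Frac}(R)/R$. This proves the claim, for $p=2$ as well.

The local Kummer images for $f$ and $f^\vee$ are exact annihilators of each other. The
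Poitou--Tate formula, see \cite[Sect.~2.3]{DDT} and \cite[I.7]{Mi}, thus reads
\[
\sum_v z(f\,|\,K_v)=\bigl(\ell(\Sel_f)-\ell(A_2(K)[f])\bigr)
-\bigl(\ell(\Sel_{f^\vee})-\ell(A_1^\vee(K)[f^\vee])\bigr).
\]
By the descent sequences and \eqref{dual}, the right hand side is
\[
z(f\,|\,K)-z(g\,|\,K)+\ell(S_2[f])-\ell(S_1[g]).
\]
Here $z(f\,|\,K)+z(g\,|\,K)=z(\pi\,|\,K)=\rk_\cO A_1(K)$. Since $f$ and $g$ are
surjective on the divisible parts, we have
\[
\ell(S_2[f])=\ell(D_2[f])+\ell(C_2[f]),\qquad \ell(S_1[g])=\ell(D_1[g])+\ell(C_1[g]),
\]
and $\ell(D_2[f])+\ell(D_1[g])$ is the $R$-corank of $D_1$. Finally, $C_1[g]$ is dual to
$C_1/fC_2$ by \eqref{dual}, so $\ell(C_2[f])-\ell(C_1[g])=\ell(C_2)-\ell(C_1)$ is even.
Hence $\sum_vz(f\,|\,K_v)$ has the parity of the $R$-corank of
$\Sel_{\fp^\infty}(A_1/K)$. Restriction to a splitting field of $N_1$ shows that this corank is
$r_p(E,\phi_\chi)+r_p(E,\phi_{\chi'})$.

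By \eqref{zdelta}, $z(f\,|\,K_v)$ is the sum of $d(M_u)+\delta(E/M_u,\chi_u,\chi'_u)$ over
the places $u\mid v$ of $M$. If there is only one $u$, then $d(M_u)$ is even; if in addition
$u$ is archimedean, then $M_u=\C$ and $\delta=0$.

If there are two places, their pairs of characters have the form $(\xi,\xi')$ and
$(\xi^{-1},\xi'^{-1})$. The dual of the inclusion $\fp(\xi)\subset\cO(\xi)$ is
$\fd^{-1}(\xi^{-1})\subset\fp^{-1}\fd^{-1}(\xi^{-1})$. Multiplication by $a$ identifies it at $\fp$
with $\fp(\xi^{-1})\subset\cO(\xi^{-1})$. So $\cF_{\xi^{-1}}=\cF_\xi^\perp$ and
$\cF_{\xi'^{-1}}=\cF_{\xi'}^\perp$, for one and the same local Tate pairing. The two values of
$\delta$ are therefore equal, and $z(f\,|\,K_v)$ is even.
\end{proof}

At a split place $\phi_\chi$ restricts to $\xi\oplus\xi^{-1}$, and the local root number is $1$.
It is also $1$ at every archimedean place, as $\dim\phi_\chi=2$. Thus
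\begin{equation}\label{wprod}
w(E,\phi_\chi)=\prod_{v\ \mathrm{nonsplit}}w(E/K_v,\phi_{\chi_v}).
\end{equation}
Call $(\cM/\cK,\cE,\xi,\xi')$ a \emph{local datum} if $\cM/\cK$ is a quadratic extension of
non-archimedean local fields of characteristic $0$, $\cE/\cK$ is an elliptic curve, and
$\xi,\xi'$ are anticyclotomic with $\xi/\xi'$ of $p$-power order. Its \emph{sign} is
\[
\epsilon:=(-1)^{\delta(\cE/\cM,\xi,\xi')}\,w(\cE/\cK,\phi_\xi)\,w(\cE/\cK,\phi_{\xi'}).
\]
A priori it depends on $\cL$. It equals $1$ if $\xi=\xi'$. Lemma~\ref{global} and
\eqref{wprod} give
\begin{equation}\label{product}
(-1)^{r_p(E,\phi_\chi)+r_p(E,\phi_{\chi'})}\,w(E,\phi_\chi)\,w(E,\phi_{\chi'})
=\prod_{v\ \mathrm{nonsplit}}\epsilon_v ,
\end{equation}
where $\epsilon_v$ is the sign of $(M_v/K_v,E,\chi_v,\chi'_v)$. The next three lemmas
prepare the proof that all these signs are trivial.

\begin{lemma}\label{cont}
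Given a local datum, a Weierstrass equation of $\cE$ has a neighbourhood, independent
of $\cL$, on which $\delta$ and the two root numbers are constant.
\end{lemma}
\begin{proof}
The root numbers depend only on a Tate module of $\cE$ at a prime different from the
residue characteristic. This Galois module is locally constant by a theorem of Kisin,
see \cite[Prop.~3.3]{DD11}.

For $\delta$ we use \eqref{zdelta}. After scaling, let $\cE_t$ run over a compact
neighbourhood of $\cE=\cE_0$ consisting of nonsingular integral equations. Let $\cN/\cM$ be a
finite Galois extension splitting $\xi$ and $\xi'$, with group $\Gamma$. By the normal basis
theorem there is an arbitrarily small open subgroup $\Lambda\subset\cN$ which is free of rank one
over $\cO_\cM[\Gamma]$. Take it so small that, for all $t$, the formal exponential maps it
isomorphically onto an open $\Gamma$-submodule $U_t\subset\cE_t(\cN)$. Put
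$Y_t:=\cE_t(\cN)/U_t$, a finite $\Gamma$-module. For any $\cO[\Gamma]$-lattice $N$ we have
$H^1(\Gamma,\Lambda\otimes N)=0$, whence an exact sequence
\[
0\to(\Lambda\otimes N)^\Gamma\to(\cE_t)_N(\cM)\to(Y_t\otimes N)^\Gamma\to0,
\]
functorial in $N$. So $z(f_{\xi,\xi'}\,|\,\cM)$ depends on $t$ only through the $\Gamma$-module $Y_t$.

The space of pairs $(t,P)$ with $P\in\cE_t(\cN)$ is compact, and the condition $P\in U_t$ is
open and closed in it. Extend representatives $P_1,\dots,P_m$ of $Y_0$ to continuous
sections near $t=0$, using the implicit function theorem. The cosets $P_i(t)+U_t$ form
an open set containing the fibre at $0$. By compactness they cover $\cE_t(\cN)$ for $t$ near
$0$. The finitely many conditions
\[
P_i-P_j\notin U_t,\qquad P_i+P_j-P_h\in U_t,\qquad \gamma P_i-P_j\in U_t\quad(\gamma\in\Gamma)
\]
which hold at $t=0$ are open. Hence $Y_t\cong Y_0$ for $t$ near $0$.
\end{proof}

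\begin{lemma}\label{tate}
Let $\cK$ have residue field of order $q\equiv-1\bmod p^2$, and uniformiser $\varpi$. Let
$\cM=\cK(\mu_{p^2})$ be its unramified quadratic extension, $\cE$ the Tate curve with period
$\varpi$, and $\kappa$ a faithful character of $\Gal(\cM(\varpi^{1/p})/\cM)$. Then $\kappa$ is
anticyclotomic, and
\[
w(\cE/\cK,\phi_\kappa)=-w(\cE/\cK,\phi_1),\qquad\delta(\cE/\cM,1,\kappa)=1 .
\]
In particular, for every $\cL$ the sign is $1$ whenever $\xi,\xi'\in\{1,\kappa\}$.
\end{lemma}
\begin{proof}
The group $\Gal(\cM(\varpi^{1/p})/\cK)$ is $C_p\rtimes C_2$, with $C_2$ acting by inversion. So
$\kappa$ is anticyclotomic. For a Tate curve and self-dual $\sigma$ one has
$w(\cE/\cK,\sigma)=\det\sigma(-1)\,(-1)^{\langle1,\sigma\rangle}$ by \cite[Thm.~2(ii)]{Ro}. The
representations $\phi_1$ and $\phi_\kappa$ have the same determinant, and contain the trivial one
with multiplicities $1$ and $0$. This gives the first formula.

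We have $\cE(\cM)=\cM^\times/\varpi^\Z=\cO_\cM^\times$. Hence $H^0(\cM,\overline W)$ has dimension one,
and $\cF_1,\cF_\kappa$ are lines by \eqref{dimF}. The line $\cF_1$ consists of unramified classes,
because $p$-th roots of units generate unramified extensions. It remains to see that an
unramified class in $\cF_\kappa$ is zero.

Put $W:=\cE[p^\infty]\otimes_{\Z_p}R(\kappa)$, so that $\overline W\cong W[\pi]$. The residue
characteristic is not $p$, so a class in $\cF_\kappa$ is represented by $g\mapsto gy-y$ for some
$y\in W$. If the class is unramified, we may change $y$ by an element of $W[\pi]$ to make it
invariant under inertia. Take $t$ in the inertia group with $\zeta:=\kappa(t)\ne1$. It acts on the
Tate module of $W$ as $\zeta$ times a unipotent matrix. Thus $\det(t-1)=(\zeta-1)^2$ kills $y$, and
so $p^2y=0$. But $G_\cM$ acts on $W[p^2]$ through the totally ramified extension
$\cM(\varpi^{1/p^2})/\cM$. So $y$ is fixed by $G_\cM$, and the class is zero.
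\end{proof}

For the rest of the section, $K\neq\Q$ is totally real and $M/K$ is a totally imaginary quadratic
extension. Hats denote finite ad\`eles. Put $T:=\widehat M^\times/\widehat K^\times$ and
$T_K:=M^\times/K^\times$. Then $T_K$ is discrete and cocompact in $T$, and the anticyclotomic
characters are the continuous characters of the profinite group $T/T_K$. Let
$T_v:=(M\otimes K_v)^\times/K_v^\times$, and let $T_v^0$ be its maximal compact subgroup. For
nonsplit $v$ we have $T_v^0=T_v$.

\begin{lemma}\label{heegner}
Suppose that a prime $\fl\mid p$ of $K$ splits in $M$. Let $E/K$ be modular, with a prime of
multiplicative reduction, and let $\chi$ be anticyclotomic with $w(E,\phi_\chi)=-1$. Then there
is an anticyclotomic character $\psi$ of $p$-power order, trivial at all nonsplit places, such that
$r_p(E,\phi_{\chi\psi})=1$.
\end{lemma}
\begin{proof}
\emph{The Shimura curve.} Let $\Pi$ be the automorphic representation attached to $E$, and $\eta$
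the quadratic character of $M/K$. We use the theorem of Tunnell and Saito
\cite[Thm.~1.3]{YZZ}. It says that at each place $v$ there is exactly one quaternion algebra
$B_v\supset M\otimes K_v$ for which the Jacquet--Langlands transfer of $\Pi_v$ exists and has a
nonzero $(T_v,\chi_v)$-equivariant functional, and that $B_v$ is split if and only if
$w(E/K_v,\phi_\chi)=\eta_v(-1)$.

The $B_v$ are ramified at all real places. As $w(E,\phi_\chi)=-1$, they are ramified at an odd number
of places in total. Hence there is a quaternion algebra $B\supset M$ over $K$ with these
completions at the finite places, and split at exactly one real place. For a compact open subgroup
$U\subset\widehat B^\times/\widehat K^\times$ let $X_U$ be the Shimura curve, with
\[
X_U(\C)=B^\times\backslash\bigl((\C\setminus\R)\times\widehat B^\times/\widehat K^\times\bigr)/U .
\]
It is projective, and irreducible over $K$. Let $\Pi_E$ be the $\Q$-vector space spanned by the
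$K$-morphisms $X_U\to E$, for varying $U$, that kill the Hodge class. With the action by right
translation, $\Pi_E\otimes\C$ is the finite part of the transfer of $\Pi$ to $B^\times$; see
\cite[Sect.~3.2]{YZZ}.

Let $o\in\C\setminus\R$ be a fixed point of $M^\times$. The CM points $[o,\beta]$ are defined over
$M^{\mathrm{ab}}$. With a suitable normalisation of the reciprocity map, $t\in T$ acts on them by
$[o,\beta]\mapsto[o,t\beta]$. The normalisation is immaterial, since $\phi_\chi=\phi_{\chi^{-1}}$.

The curve $E$ has no complex multiplication, so the theorem of Nekov\'a\v r \cite[Thm.~3.2]{Ne07}
applies in the following form. Let $h\in\Pi_E$, let $x$ be such a CM point, and let $\theta$ be
anticyclotomic. If the $\theta$-component of $h(x)$ in $E(M^{\mathrm{ab}})\otimes\C$ is nonzero,
then, over the field cut out by $\theta$, the $\theta$-component of the Mordell--Weil group has rank
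one and that of $\Sha$ is finite. In particular $r_p(E,\phi_\theta)=1$. So it suffices to find a
nonzero component with $\theta=\chi\psi$.

\emph{The points.} Choose a nonzero $\varphi=\otimes\varphi_v\in\Pi_E\otimes\C$ such that $T_v^0$ acts
on $\varphi_v$ by $\chi_v$ for every finite $v\ne\fl$. At nonsplit $v$ this is possible by the choice
of $B_v$, as $T_v$ is compact. At split $v$ such a vector exists in the Kirillov model. At almost
all $v$ we take the spherical vector. Let $U=\prod U_v$ fix $\varphi$, and put $X:=X_U$,
\[
T_U:=\prod_{v\ne\fl}(T_v\cap U_v),\qquad \cG:=T/T_KT_U .
\]
The character $\chi$ factors through $\cG$. The image of $T_\fl^0\cong\cO_{K_\fl}^\times$ is open in
$\cG$. Hence the torsion subgroup $\cG_0$ of $\cG$ is finite, and $\cG/\cG_0$ is a pro-$p$ group.
The image $\cG_1$ of $\prod_{v\ne\fl}T_v^0$ is finite, so $\cG_1\subseteq\cG_0$.

Identify $B_\fl$ with the $2\times2$ matrices over $K_\fl$ so that $T_\fl$ is the diagonal torus.
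Let $\varpi$ be a uniformiser at $\fl$, and set
\[
\beta_n:=\begin{pmatrix}1&\varpi^{-n}\\0&1\end{pmatrix}\in B_\fl^\times,\qquad
x_n:=[o,\beta_n],\qquad
y_n:=\sum_{\sigma\in\cG_0}\chi(\sigma)^{-1}\varphi(\sigma x_n).
\]
The Galois action on the $x_n$ factors through $\cG$. If some $y_n$ is nonzero, then $\varphi(x_n)$
has a nonzero $\chi\psi$-component for a character $\psi$ of $\cG/\cG_0$. The same then holds for
some $h\in\Pi_E$ in place of $\varphi$. Such a $\psi$ has $p$-power order and is trivial on $\cG_1$,
hence at all nonsplit places. It remains to prove that some $y_n$ is nonzero.

For $t\in\prod_{v\ne\fl}T_v^0$ we have
$\varphi([o,t\beta_n])=\varphi([o,\beta_nt])=\chi(t)\varphi(x_n)$, and the same holds for the Galois
conjugates of $x_n$. So, if $\sigma_1=1,\sigma_2,\dots,\sigma_s$ represent $\cG_0/\cG_1$, then
\begin{equation}\label{yn}
y_n=|\cG_1|\sum_{i=1}^s\chi(\sigma_i)^{-1}\varphi(\sigma_ix_n).
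\end{equation}

\emph{Zariski density.} We claim that the closure of the points
$P_n:=(\sigma_1x_n,\dots,\sigma_sx_n)$ contains a connected component of $X_\C^s$. The $P_n$ are
special points in one Hecke orbit, for which the Andr\'e--Oort conjecture is a theorem \cite{KY}.
Their closure is thus a finite union of special subvarieties. Let $Z$ be one of its irreducible
components containing $P_n$ for infinitely many $n$.

Suppose that $Z$ is not a component of $X_\C^s$. Then either some coordinate is constant on $Z$, or
two coordinates are related by a Hecke correspondence. Indeed, if no coordinate is constant, the
generic Mumford--Tate group of $Z$ is a proper subgroup of the $s$-th power of the $\Q$-simple group
$\operatorname{Res}_{K/\Q}PB^\times$, and it surjects onto each factor. By Goursat's lemma its
projection to some pair of factors is the graph of an automorphism. This automorphism preserves the
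split real place of $K$, so it is trivial on $K$, and hence inner.

A coordinate cannot be constant. An equality $x_n=x_m$ implies $\beta_n\in T_\fl\beta_mU_\fl$,
whereas $\beta_n$ leaves every compact subset of $T_\fl\backslash\mathrm{PGL}_2(K_\fl)$ as
$n\to\infty$.

Now suppose that $(\sigma_ix_n,\sigma_jx_n)$, with $i\ne j$, lies on a fixed Hecke correspondence for
infinitely many $n$. Let $t\in T$ lift $\sigma_i^{-1}\sigma_j$. The stabiliser of $o$ in $B^\times$ is
$M^\times$. So there are a compact double coset $\Omega=U\omega U$ and elements $m_n\in T_K$ with
\[
u_n:=m_nt\in\beta_n\Omega\beta_n^{-1}
\]
for these $n$. Away from $\fl$, the $u_n$ stay in a compact set. At $\fl$, write
$u_{n,\fl}=\operatorname{diag}(\alpha_n,1)$. The matrices
\[
\beta_n^{-1}u_{n,\fl}\beta_n=\begin{pmatrix}\alpha_n&(\alpha_n-1)\varpi^{-n}\\0&1\end{pmatrix}
\]
are bounded in $\mathrm{PGL}_2(K_\fl)$, so $\alpha_n\to1$. As $T_K$ is discrete, $u_n$ equals a fixed
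element $u$ for infinitely many $n$, and $u_\fl=1$. The image $\sigma_i^{-1}\sigma_j$ of $u$ in $\cG$ has
finite order, so $u^e\in mT_U$ for some $e\ge1$ and $m\in T_K$. Comparing components at $\fl$ gives
$m=1$. Hence $u\in\prod_{v\ne\fl}T_v^0$ and $\sigma_i^{-1}\sigma_j\in\cG_1$, a contradiction. This
proves the claim.

\emph{Conclusion.} Assume that all $y_n$ vanish. Choose a $\Q$-linear map $\C\to\Q$ which sends
$\varphi$ to a nonzero element of $\Pi_E$. Apply it to \eqref{yn} and clear denominators. We obtain
$K$-morphisms $h_1,\dots,h_s:X\to E$, with $h_1\ne0$ in $\Pi_E$, such that
$\sum_ih_i(\sigma_ix_n)$ is a torsion point of $E(M^{\mathrm{ab}})$ for every $n$. By Serre's open
image theorem \cite{Se72} there are only finitely many such points. So the morphism $\sum_ih_i$
takes finitely many values on a dense subset of $Z$, and is constant on $Z$. Then $h_1$ is constant
on one geometric component of $X$, and by Galois conjugation on each of them. As $h_1$ kills the
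Hodge class, this forces $h_1=0$ in $\Pi_E$, a contradiction.
\end{proof}

\begin{lemma}\label{local}
For each local datum there is a number field $\cL_0$ such that its sign is $1$ for all
$\cL\supseteq\cL_0$.
\end{lemma}
\begin{proof}
Let $(\cM/\cK,\cE,\xi,\xi')$ be the datum, with residue characteristic $l$. By weak approximation and
Krasner's lemma there is a totally real field $K$ with $K\otimes\Q_l\cong\cK\times\Q_l$. It has a place
$v_0$ with $K_{v_0}=\cK$, and a place $\fl\ne v_0$ above $p$. Choose a totally imaginary quadratic
extension $M/K$ with $M_{v_0}=\cM$, in which $\fl$ splits. By Chebotarev's theorem there is a prime
$v_1\ne v_0$ of $K$ whose Frobenius in $M(\mu_{p^2})/K$ is complex conjugation. Then
$M_{v_1}/K_{v_1}$ is as in Lemma~\ref{tate}; let $\kappa$ be the character given there.

Consider the elliptic curves $E/K$ which are close to $\cE$ at $v_0$, and close to the Tate curve of
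Lemma~\ref{tate} at $v_1$. Here ``close'' is meant in the sense of Lemma~\ref{cont}, and we also
require multiplicative reduction at $v_1$. By weak approximation these curves have infinitely many
$j$-invariants. Over a fixed totally real field, only finitely many $j$-invariants belong to
non-modular curves \cite[Thm.~5]{FLS}. So we may take $E$ modular.

The compact group $\prod_{v\ \mathrm{nonsplit}}T_v$ embeds in $T/T_K$, since an element of $T_K$ which is
trivial at $\fl$ is trivial. Every continuous character of this group therefore extends to an
anticyclotomic character. If it has $p$-power order, so does the $p$-primary part of the extension,
which is again an extension. Thus, for any $i,i'\in\{0,1\}$, there are anticyclotomic $\chi,\chi'$ with
$\chi/\chi'$ of $p$-power order and
\[
(\chi_{v_0},\chi'_{v_0})=(\xi,\xi'),\qquad(\chi_{v_1},\chi'_{v_1})=(\kappa^i,\kappa^{i'}),
\]
both trivial at all other nonsplit places. By \eqref{wprod} and Lemma~\ref{tate} we can choose $i$ and
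$i'$ so that $w(E,\phi_\chi)=w(E,\phi_{\chi'})=-1$.

Now multiply each of $\chi,\chi'$ by the character provided for it by Lemma~\ref{heegner}. All the
properties above are preserved, and in addition $r_p(E,\phi_\chi)=r_p(E,\phi_{\chi'})=1$. Let $\cL_0$
contain the values of $\chi$, $\chi'$ and $\kappa$. For $\cL\supseteq\cL_0$, formula \eqref{product}
becomes $1=\epsilon_{v_0}\epsilon_{v_1}$. By Lemmas~\ref{cont} and \ref{tate}, $\epsilon_{v_1}=1$, and
$\epsilon_{v_0}$ is the sign of the given datum.
\end{proof}

Return to the setting of Theorem~\ref{dihthm}. There are only finitely many nonsplit places with
$\chi_v\ne\chi'_v$. Choose $\cL$ so large that Lemma~\ref{local} applies to all of them. Then the right
hand side of \eqref{product} is $1$, which proves Theorem~\ref{dihthm}.

\section{Related work and remarks}

The closest earlier work is that of T.~and V.~Dokchitser. Orthogonal induction is already applied to
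the parity of twists in \cite[Sect.~4.ii]{DD09}. The results there, and \cite[Thm.~1.11]{DD11}, concern
extensions of abelian groups by $p$-groups; this restriction keeps the dihedral subquotients to
order $2p^n$, see \cite[Rem.~4.7]{DD09}. Further results of this kind are in \cite{Do} and, for
Panchishkin representations, in \cite{GJS}. The idea of proving a local identity by approximating
it over a totally real field is taken from \cite{DD11}, where the global input is parity for the
untwisted curve.

The constants $\delta$, and Lemma~\ref{global} for odd $p$, go back to Mazur and Rubin \cite{MR}.
Our proof is a form of Cassels' isogeny argument; the quadratic form $Q$ makes it work for $p=2$.
Parity under congruences of Artin twists was studied by Greenberg \cite{Gr}. The agreement of
$\delta$ with root numbers was proved for odd $p$ in various cases by Chetty \cite{Ch}, by
Nekov\'a\v r \cite{Ne15,Ne18} (away from $p$, and in a tame potentially Barsotti--Tate case at $p$),
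and by Burungale, Kobayashi, Nakamura and Ota \cite{BKNO} (rank two representations of $G_{\Q_p}$).
These results do not cover the general local datum of Lemma~\ref{local}.

Lemma~\ref{heegner} is a variant of the non-vanishing theorems of Cornut--Vatsal \cite{CV} and
Aflalo--Nekov\'a\v r \cite{AN}, and the use of the Andr\'e--Oort conjecture in it is due to Cornut
\cite{Co}. We gave a proof because we need arbitrary local components.

Finiteness of $\Sha$ enters only in Section 2. The preprint \cite{Ge} refers to this finiteness as
recently established. We have not examined that proof and have kept the hypothesis; granting it,
Theorem~\ref{mainthm} gives \eqref{parity} for all elliptic curves over number fields.

Without any hypothesis, the argument of Section 2 gives
$(-1)^{r_2(E,\tau)}=w(E,\tau)$ for every orthogonal $\tau$ of even degree when $G$ is a $2$-group. To
see this, define $\Delta_L$ using $r_2$. By \cite[Cor.~1.6]{DD11}, $2$-parity holds over every quadratic
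extension of a field of definition of $E$, so \eqref{base} holds for all $L\ne K$. In case (b) the
characters $\lambda$ and $\overline\lambda$ are conjugate over $\Q_2$, and in case (c) only $p=2$ is used.
Only the terms of type (a) with $H=G$ can then contribute, each with the sign $\Delta_K(1)$, and so
$\Delta_K(\tau)=\Delta_K(1)^{\dim\tau}$.

\end{document}
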